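\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Optimal Nonlinear Dependence]{Optimal Exponents in the Schauder Estimates for the Monge-Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the Hessian of a strictly convex solution of $\det D^2u=f$, $\lambda\le f\le\Lambda$, grows with the $C^\alpha$ norm of $f$. First, we show that in every dimension the optimal exponent for $\|D^2u\|_{L^\infty}$ is $(1-\beta_n)/\alpha$, where $\beta_n$ is the optimal H\"older exponent of $\nabla u$ for measurable $f$. Second, we compute $\beta_2$ and show that in the plane the optimal exponent for $\|D^2u\|_{C^\alpha}$ is $1+(1-\beta_2)/\alpha$. Finally, we prove that for $n\ge3$ the analogous formula is correct up to an additive error of at most $n/2$, but is false when $\Lambda/\lambda$ is large.
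\end{abstract}
\maketitle

\section{Introduction}

For the Poisson equation $\Delta v=g$, Schauder's estimate bounds $D^2v$ in $C^\alpha$ linearly in terms of $\|g\|_{C^\alpha}$. The Monge-Amp\`ere equation
\begin{equation}\label{MA}
\det D^2u=f\quad\text{in }B_1\subset\mathbb R^n,\qquad \lambda\le f\le\Lambda,
\end{equation}
also gains two derivatives \cite{C2}, but Figalli, Jhaveri, and Mooney \cite{FJM} discovered that the corresponding estimate is not linear.

Throughout, $n\ge2$, $0<\lambda<\Lambda$, $\alpha\in(0,1)$, and a \emph{solution} is a strictly convex Alexandrov solution of \eqref{MA}. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda$, and the modulus of strict convexity of $u$. Set $M:=\max\{1,[f]_{C^\alpha(B_1)}\}$. We are concerned with the following question.

\medskip
\noindent What is the infimum $\rho_n=\rho_n(\alpha,\Lambda/\lambda)$ of the exponents $\rho$ such that all solutions satisfy
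\[
\|D^2u\|_{C^\alpha(B_{1/2})}\le CM^\rho,
\]
with $C$ depending only on $\alpha$, $\rho$, and universal quantities?
\medskip

In \cite{FJM} it is shown that $\rho_n\le2\sigma/\alpha$, where $\sigma\ge2$ is the exponent of strict convexity, which is unbounded as $\Lambda/\lambda\to\infty$. The examples there give lower bounds approaching $\frac12(1+\frac1\alpha)$. For bounded $M$, the same paper places the best constant between $e^{c/\alpha}$ and $e^{(C/\alpha)\log(1/\alpha)}$. Cheng and O'Neill \cite{CO} removed the logarithm by proving the bound $C(CM)^{\hat C/\alpha}/(\alpha(1-\alpha))$, with an unspecified $\hat C=\hat C(n,\Lambda/\lambda)$. More recently, Hung, Liu, and Trudinger \cite{HLT} derived the Hessian bound for Dini continuous $f$ from a three-point maximum principle, and the sharp Sobolev exponent for measurable $f$ was found in \cite{LYYZ,LL}.

Our answer involves the regularity theory for measurable $f$. Call $\beta\in[0,1]$ \emph{admissible} if all solutions satisfy $[\nabla u]_{C^\beta(B_{1/2})}\le C$, with $C$ depending only on $\beta$ and universal quantities. Let $\beta_n=\beta_n(\Lambda/\lambda)$ be the supremum of the admissible exponents. It is positive by \cite{C3}. We prove two upper bounds.

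\begin{thm}\label{T1}
Let $\beta$ be admissible and $\kappa:=1-\beta$. Every solution with $f\in C^\alpha(B_1)$ satisfies
\[
\|D^2u\|_{L^\infty(B_{1/2})}\le e^{C/\alpha}M^{\frac\kappa\alpha}
\qquad\text{and}\qquad
\|D^2u\|_{C^\alpha(B_{1/2})}\le\frac{e^{C/\alpha}}{1-\alpha}\,M^{1+\frac\kappa\alpha+\frac{n\kappa}2},
\]
where $C$ depends only on $\beta$ and universal quantities.
\end{thm}

In particular, the exponent $1/\alpha$ works in the first estimate for all $n$, $\lambda$, and $\Lambda$.

\begin{thm}\label{T2}
Let $n=2$. Then
\[
\beta_2=\frac{\pi}{2\arctan\big((\Lambda/\lambda)^{1/4}\big)}-1,
\]
this exponent is admissible, and every solution with $f\in C^\alpha(B_1)$ satisfies
\[
\|D^2u\|_{C^\alpha(B_{1/2})}\le\frac{e^{C/\alpha}}{1-\alpha}\,M^{1+\frac{1-\beta_2}\alpha}
\]
with $C$ universal.
\end{thm}

Adding a quadratic in the remaining variables shows that $\beta_n\le\beta_2<1$, so $\beta_n\to0$ as $\Lambda/\lambda\to\infty$. Next come the lower bounds.

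\begin{thm}\label{T3}
\begin{enumerate}
\item[(i)] For all $n,\alpha,\lambda,\Lambda$, the estimate $\|D^2u\|_{L^\infty(B_{1/2})}\le CM^s$ fails if $s<(1-\beta_n)/\alpha$. Moreover, $\rho_n\ge1+(1-\beta_n)/\alpha$.
\item[(ii)] Let $n=2$. There are $c,M_0>0$ and a modulus of strict convexity, depending only on $\lambda$ and $\Lambda$, such that for every $\alpha$ and every $M\ge M_0$, some solution with this modulus satisfies
\[
[f]_{C^\alpha(B_1)}\le M\qquad\text{and}\qquad[D^2u]_{C^\alpha(B_{1/2})}\ge c\,(M/M_0)^{1+\frac{1-\beta_2}\alpha}.
\]
\item[(iii)] If $n\ge3$ and $\Lambda/\lambda$ is large enough, depending on $\alpha$, then $\rho_n\ge1+\frac1\alpha+\frac\alpha{200}$.
\end{enumerate}
\end{thm}

Thus the exponent of the Hessian bound is identified in every dimension, and $\rho_2=1+(1-\beta_2)/\alpha$. For $n\ge3$ we obtain
\[
0\le\rho_n-\Big(1+\frac{1-\beta_n}\alpha\Big)\le\frac{n(1-\beta_n)}2,
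\]
and the first inequality can be strict. We do not determine this difference exactly, nor do we compute $\beta_n$ for $n\ge3$.

The idea behind these results is as follows. The right-hand side is almost constant below the scale $\ell=M^{-1/\alpha}$. Perturbation arguments wait until a whole section has diameter $\ell$. We show that $u_{\xi\xi}$ stops growing much earlier, as soon as the chord of the section in the direction $\xi$ has length $\ell$. At that moment the second difference quotients are at most $\ell^{\beta-1}$. In the plane, $u_{\xi\xi}$ is also $C^\alpha$ along the chord from then on. In higher dimensions, the roughness of $f$ in the other variables can make $u_{\xi\xi}$ oscillate at much finer scales.

Sections~\ref{S2}, \ref{S3}, and \ref{S4} contain the proofs of the three theorems, in order. The Appendix records a fact about finite differences.

\section{Proof of Theorem \ref{T1}}\label{S2}

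We write $c,C$ for positive universal constants, which may also depend on $\beta$, and $a\sim b$ if $ca\le b\le Ca$. We set $\Delta_zw(x):=w(x+z)-w(x)$. By covering and scaling, the radii in our interior estimates can be changed at will.

We use the following standard facts \cite{C1,C2,C3}, \cite[Chapter 4]{F}. Let $l_x$ be the tangent plane of $u$ at $x$, and $Z_h(x):=\{u<l_x+h\}$. After subtracting an affine function,
\begin{equation}\label{conv}
|\nabla u(x)|\le C\quad\text{and}\quad(u-l_x)(z)\ge c|z-x|^\sigma\qquad\forall x,z\in B_{15/16},
\end{equation}
with $\sigma\ge2$ universal. For $x\in B_{7/8}$ and $h\le c$, we have $Z_h(x)\subset B_{15/16}$, and there is a linear map $L$ with
\[
x+LB_2\subset Z_h(x)\subset x+LB_C\qquad\text{and}\qquad|\det L|^{2/n}\sim h.
\]
We may compose $L$ on the right with any orthogonal map. The \emph{normalization}
\[
\tilde u(z):=|\det L|^{-2/n}(u-l_x)(x+Lz)
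\]
is a solution with right-hand side $\tilde f(z)=f(x+Lz)$ and a universal modulus of strict convexity. A convex function with Monge-Amp\`ere density in $[\lambda,\Lambda]$ which is uniformly close to $u$ also has a universal modulus in the interior, since its sections of a fixed height are compactly contained. Finally, $u\in C^{2,\alpha}_{\rm loc}$ if $f\in C^\alpha$.

The main step is an estimate in a single direction. We prove it by the three-point method of \cite{HLT}, with a test function chosen to keep track of the scale.

\begin{lem}\label{dir}
Let $u$ be a solution with $f\in C^\alpha(B_1)$. Let $|\xi|=1$, $0<\epsilon\le10^{-5}$, and $0<\ell\le1/8$, and assume that
\[
|\log f(x+t\xi)-\log f(x)|\le\epsilon(|t|/\ell)^\alpha\qquad\text{for }|t|\le\ell.
\]
Then $u_{\xi\xi}\le Ce^{512\epsilon/\alpha}\ell^{-\kappa}$ in $B_{1/2}$.
\end{lem}

\begin{proof}
For $x\in\overline B_{3/4}$ and $a,b\in(0,\ell]$, consider the second divided difference
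\[
F(x,a,b):=\frac1{ab}\Big(\frac b{a+b}u(x+a\xi)+\frac a{a+b}u(x-b\xi)-u(x)\Big).
\]
It is an average of $u_{\xi\xi}/2$, so it extends to a positive $C^\alpha$ function for $a,b\in[0,\ell]$. By the mean value theorem,
\begin{equation}\label{Fb}
F\le C(a+b)^{-\kappa}\le C(a+b)^{-1}.
\end{equation}
Let $k(s):=\frac{256\epsilon}\alpha(s/\ell)^{\alpha/2}+\frac1{50}(s/\ell)^{1/2}$. On $(0,\ell]$, the function $\sqrt s\,k'(s)$ is nonincreasing, and
\begin{equation}\label{k}
128\epsilon(s/\ell)^\alpha\le sk'\le\tfrac1{48},\qquad-k''\le k'/s,\qquad\sqrt s\,k'\ge\tfrac1{100}.
\end{equation}

\emph{Step 1: localization.} Set $G:=Fe^{k(a)+k(b)}$. Let $(\bar x,\bar a,\bar b)$ maximize $(3/4-|x|)^{2\sigma}G$, and put $d:=3/4-|\bar x|$ and $\bar G:=G(\bar x,\bar a,\bar b)$. Then $G\le4^\sigma\bar G$ for $x\in\overline B_{d/2}(\bar x)$. By \eqref{conv}, we can choose $A=Cd^{-\sigma}$ so that $\mu:=1+A(u-l_{\bar x})$ exceeds $4^\sigma$ on $\partial B_{d/2}(\bar x)$.

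Let $(x,a,b)$ maximize $G/\mu$ on $\overline B_{d/2}(\bar x)\times[0,\ell]^2$. Then $x$ is an interior point and $G(x,a,b)\ge\bar G$. Also $a,b>0$, because $F$ is $C^\alpha$ while $k$ grows like $s^{\alpha/2}$. Replacing $\xi$ by $-\xi$ if necessary, assume $b\le a$. It suffices to show that at this point
\begin{equation}\label{goal}
F\le C(\ell^{-\kappa}+A^2),
\end{equation}
for then $d^{2\sigma}\bar G\le Ce^{2k(\ell)}\ell^{-\kappa}$, and $G(\cdot,0,0)=u_{\xi\xi}/2$.

Write $p:=k'(a)\le q:=k'(b)$ and $m:=\mu_\xi(x)/\mu(x)$, so that $|m|\le CA$. By \eqref{Fb} and \eqref{k}, the bound \eqref{goal} holds if $a=\ell$ or if $q\le CA$. Hence we may assume that $a<\ell$ and $|m|\le q/48$, and we must prove that $q\le CA$. Note that a multiple of $\mu e^{-k(a)-k(b)}$ touches $F$ from above at $(x,a,b)$.

\emph{Step 2: moving one point at a time.} Let $g(t):=u(x+t\xi)$, and view $F=g[t_0,t_1,t_2]$ as a function of the nodes $(t_0,t_1,t_2)=(-b,0,a)$. Differentiating Newton's interpolation formula twice in one node gives
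\[
g''(t_i)=2F+P'(t_i)\,\partial_{t_i}^2F+P''(t_i)\,\partial_{t_i}F,\qquad P(t):=(t+b)t(t-a).
\]
By the touching condition, $\partial_aF=-pF$ and $\partial_a^2F\le(p^2+p/a)F$, and similarly for $b$. Therefore
\[
\frac{g''(a)}F\le2-(3a+b)p+(a+b)ap^2,\qquad\frac{g''(-b)}F\le2-(a+3b)q+(a+b)bq^2.
\]
Define the positive matrices
\[
X:=(1+abAF)D^2u(x),\qquad Y:=\frac b{a+b}D^2u(x+a\xi)+\frac a{a+b}D^2u(x-b\xi).
\]
Since $bq\le1/48$, we get
\begin{equation}\label{Y}
\frac{Y_{\xi\xi}}F\le2-bp-aq-\frac{2ab}{a+b}(p+q)+ab(p^2+q^2)\le2-bp-aq-bq+\frac{aq}{24}\le2.
\end{equation}
Moving the middle node replaces $(x,a,b)$ by $(x+t\xi,a-t,b+t)$. Thus
\[
\frac{\partial_{t_1}F}F=m+p-q,\qquad\frac{\partial_{t_1}^2F}F\le Ag''(0)+2|m|q+q^2+\frac pa+\frac qb.
\]
As $g''(0)=2F-ab\,\partial^2_{t_1}F-2(a-b)\partial_{t_1}F$, it follows that
\[
\frac{X_{\xi\xi}}F\ge2-bp-aq+2(a-b)(q-p)-\frac{aq}{12}.
\]
Now $bq+2(a-b)(q-p)\ge aq/4$. This is clear if $a\le4b$, and otherwise it holds because $p\le q/2$. Hence $X_{\xi\xi}-Y_{\xi\xi}\ge aqF/8$, and by \eqref{Y},
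\begin{equation}\label{gain}
X_{\xi\xi}\ge(1+bq/16)Y_{\xi\xi}.
\end{equation}

\emph{Step 3: moving the three points together.} The inequality $D_x^2F\le FD^2\mu/\mu\le FA\,D^2u(x)$ says that $Y\le X$. So all eigenvalues of $Y^{-1}X$ are at least $1$, and by \eqref{gain} one of them is at least $1+bq/16$. By the concavity of $\log\det$, the inequality $ba^{\alpha-1}\le b^\alpha$, and \eqref{k},
\[
\log\det Y\ge\log f(x)-2\epsilon(b/\ell)^\alpha\ge\log f(x)-bq/64.
\]
Consequently,
\[
\log f(x)+nabAF\ge\log\det X\ge\log\det Y+bq/32\ge\log f(x)+bq/64.
\]
Since $aF\le C$, we conclude that $q\le CA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Lemma~\ref{dir} applies in every direction with $\epsilon=10^{-5}$ and $\ell=(c/M)^{1/\alpha}$. This gives the first estimate, which we record as
\begin{equation}\label{K}
\lambda K^{1-n}\Id\le D^2u\le K\Id\quad\text{in }B_{15/16},\qquad K:=e^{C/\alpha}M^{\kappa/\alpha}.
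\end{equation}
Fix $x\in B_{3/4}$, set $r:=(c\alpha/M)^{1/\alpha}$ and $h:=r^2K^{1-n}$, and normalize $Z_h(x)$. By \eqref{K},
\[
\|L\|\le Cr\qquad\text{and}\qquad\|L^{-1}\|\le C\sqrt{K/h}=CK^{n/2}/r.
\]
Hence $[\log\tilde f]_{C^\alpha}\le10^{-5}\alpha$ if $c$ is small. Lemma~\ref{dir}, now with $\epsilon=10^{-5}\alpha$ and $\ell=1/8$, gives $D^2\tilde u\sim\Id$ in $B_{1/2}$.

We continue with the dyadic comparison of \cite{JW}. The sections $\{\tilde u<c4^{-j}\}$ are comparable to $B_{2^{-j}}$. Let $w_j$ solve $\det D^2w_j=\tilde f(0)$ there, with boundary values $\tilde u$. By comparison, $|\tilde u-w_j|\le C2^{-j(2+\alpha)}$. By Pogorelov's estimate and higher regularity, the quadratic rescalings of the $w_j$ are uniformly convex and smooth in the interior, with universal bounds. The linear equation satisfied by $w_{j+1}-w_j$ then gives $|D^3(w_{j+1}-w_j)|\le C2^{j(1-\alpha)}$ in $B_{c2^{-j}}$. Summing, $|D^3w_j|\le C2^{j(1-\alpha)}/(1-\alpha)$ there. Choosing $2^{-j}\sim|z|$, we find
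\[
|\Delta_z^3\tilde u(0)|\le\frac C{1-\alpha}|z|^{2+\alpha}\qquad\text{for }|z|\le c.
\]
In the original variables,
\[
|\Delta_z^3u(x)|\le\frac C{1-\alpha}K\big(K^{n/2}/r\big)^\alpha|z|^{2+\alpha}
\]
for $|z|\le crK^{-n/2}$. For larger $z$ with $x+3z\in B_{3/4}$, the same bound follows from $|\Delta^3_zu|\le2K|z|^2$. Since $(K^{n/2}/r)^\alpha\le CM^{1+n\kappa/2}/\alpha$, Lemma~\ref{diff} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S3}

Let $n=2$. Multiplying $u$ by a constant, we assume that $\lambda=\tau^2$ and $\Lambda=\tau^{-2}$. Define $p>2$ by $\tan\frac\pi{2p}=\tau$. The claimed value of $\beta_2$ is $1/(p-1)$.

We use the partial Legendre transform. Let $u$ be a $C^2$ solution with $u(0)=0$ and $\nabla u(0)=0$. The map $T(x):=(x_1,u_2(x))$ is a diffeomorphism onto its image, and $v(Tx):=x_2u_2(x)-u(x)$ satisfies
\begin{equation}\label{PL}
v_2=x_2,\qquad v_{22}=1/u_{22},\qquad v_{11}+av_{22}=0,\qquad a:=f\circ T^{-1}.
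\end{equation}
By \eqref{conv} and convexity, $\pm u_2(x_1,\pm1/4)\ge c$ for $|x_1|\le c$. Hence $T(B_{1/2})\supset B_{2r_0}$ with $r_0$ universal.

As in \cite{LYYZ}, we regard $v_{22}$ as a positive solution of the adjoint equation. The functions below, built from complex powers in sectors, are reminiscent of the extremals of Piccinini and Spagnolo \cite{PS}.

\begin{lem}\label{beta}
The exponent $1/(p-1)$ is admissible. Moreover, there is an entire solution $\bar u$ with $\bar u(0,x_2)=c|x_2|^{p/(p-1)}$. Hence $\beta_2=1/(p-1)$.
\end{lem}

\begin{proof}
For the first claim, we may assume by approximation that $u$ is smooth. It suffices to prove that $u(x)\le C|x|^{p/(p-1)}$ near the origin when $u(0)=0$ and $\nabla u(0)=0$. Define
\[
G(z):=\re\,(|z_1|+i\tau z_2)^{2-p}\quad\text{for }|z_2|\le|z_1|,\qquad G(z_2,z_1)=G(z_1,z_2).
\]
In the first region, the argument of $|z_1|+i\tau z_2$ lies in $[-\frac\pi{2p},\frac\pi{2p}]$. Therefore $G\sim|z|^{2-p}$, and $|\nabla G|\sim|z|^{1-p}$ by homogeneity. On $\{z_1=z_2\}$, the one-sided value of $G_1-G_2$ is a multiple of $\re[(1-i\tau)(1+i\tau)^{1-p}]=0$. So $G$ is locally $C^{1,1}$ away from the origin. In the first region, $G_{11}\ge0$ and $G_{22}=-\tau^2G_{11}$. Using this and the symmetric statement,
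\[
G_{11}+aG_{22}\ge0\quad\text{a.e., whenever }\tau^2\le a\le\tau^{-2}.
\]

Let $\mu:=v_{22}\,dz$, which is the image of Lebesgue measure under $T$. For $\phi\in C^{1,1}_c(B_{r_0})$,
\begin{equation}\label{adj}
\int(\phi_{11}+a\phi_{22})\,d\mu=\int(\phi_{11}v_{22}-\phi_{22}v_{11})\,dz=0.
\end{equation}
Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,1]$, $\chi''>0$ on $(1,2)$, and $\chi'=1$ on $[2,\infty)$. Take $s_0$ large and universal, $s_1:=r^{2-p}\ge2s_0$, and
\[
\zeta(s):=s_0\chi(s/s_0)-s_1\chi(s/s_1),\qquad\phi:=\zeta(G).
\]
Then $\phi$ is constant near the origin and $\zeta'\ge0$, so $\phi_{11}+a\phi_{22}\ge\zeta''(G)(G_1^2+aG_2^2)$. The right-hand side is at least $c$ on a disc of universal size. This disc has $\mu$-measure at least $c$, since $T$ has a universal modulus of continuity. The negative part of the right-hand side is at most $Cr^{-p}$ and is supported in $B_{Cr}$. Thus \eqref{adj} gives
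\[
\mu(B_r)\ge cr^p\qquad\text{for }r\le r_0.
\]

Now normalize $Z_h=Z_h(0)$ with $L$ lower triangular and with positive diagonal, and let $d:=L_{11}\sim\sup_{Z_h}|x_1|$. The map $\tilde T$ associated with $\tilde u$ satisfies $T\circ L=d\,\tilde T$. Hence $T(Z_h)\supset B_{cd}$, and
\[
cd^p\le\mu(B_{cd})\le|Z_h|\le Ch.
\]
The choice of the axes was arbitrary, so $\|L\|\le Ch^{1/p}$. Then $\|L^{-1}\|=\|L\|/|\det L|\le Ch^{1/p-1}$, that is, $Z_h\supset B_{ch^{1-1/p}}$. This is the desired bound.

For the second claim, let
\[
\bar v(z):=-\re\,(|z_1|+i\tau z_2)^p\quad\text{for }|z_2|\le|z_1|,\qquad\bar v(z_2,z_1)=-\bar v(z_1,z_2).
\]
The first expression vanishes on the diagonals, so $\bar v\in C^{1,1}_{\rm loc}$. Almost everywhere, $\bar v_{22}\sim|z|^{p-2}$ and $-\bar v_{11}/\bar v_{22}\in\{\lambda,\Lambda\}$. Hence $\bar u(x):=\sup_s\{x_2s-\bar v(x_1,s)\}$ is convex, differentiable at the origin, and locally $C^{1,1}$ elsewhere, with $\det D^2\bar u\in\{\lambda,\Lambda\}$ a.e. It is therefore an Alexandrov solution, and in the plane such solutions are strictly convex. Finally, $\bar v(0,s)=|s|^p$ gives the formula for $\bar u(0,\cdot)$.
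\end{proof}

The next lemma is a Schauder estimate in one direction. Estimates of this kind are known for linear equations \cite{DK,TW}; see also \cite{Li} for the planar Monge-Amp\`ere equation. We give the proof because we need the dependence on $\alpha$.

\begin{lem}\label{part}
There is a universal $\delta>0$ such that if $f\in C^\alpha(B_1)$ and $|f(x+te_2)-f(x)|\le\delta\alpha|t|^\alpha$, then
\[
|\Delta^3_{te_2}u(0)|\le\frac C{\alpha(1-\alpha)}|t|^{2+\alpha}\qquad\text{for }|t|\le c.
\]
\end{lem}

\begin{proof}
Subtract $l_0$ from $u$. By Lemma~\ref{dir}, $u_{22}\le C$ in $B_{1/2}$. Thus $v_{22}\ge c$ and $|v|\le C$ in $B_{2r_0}$.

Suppose that in some $B_r(z)\subset B_{r_0}$ we have $v_{22}\le S$ and $|\Delta_{te_2}a|\le\epsilon|t|^\nu$, with $\nu\in(0,1)$. Let $r_j:=2^{-j}r$, and let $w_j$ solve
\[
\partial_{11}w_j+a(\cdot,z_2)\,\partial_{22}w_j=0\quad\text{in }B_{r_j}(z),\qquad w_j=v\quad\text{on }\partial B_{r_j}(z).
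\]
By the maximum principle, $|v-w_j|\le C\epsilon Sr_j^{2+\nu}$. The frozen operator commutes with vertical translations. So the Krylov-Safonov estimate, applied repeatedly to difference quotients, gives for $i=2,3$
\[
|\partial_2^iw_0|\le Cr^{-i}\quad\text{in }B_{r/4}(z),\qquad|\partial_2^i(w_{j+1}-w_j)|\le C\epsilon Sr_j^{2+\nu-i}\quad\text{in }B_{r_j/4}(z).
\]
Summing up to $r_j\sim|t|$, we obtain for $|t|\le cr$
\begin{equation}\label{two}
|\Delta^2_{te_2}v(z)|\le C\Big(\frac1{r^2}+\frac{\epsilon S}\nu\Big)t^2,\qquad|\Delta^3_{te_2}v(z)|\le C\Big(\frac1{r^3}+\frac{\epsilon S}{1-\nu}\Big)|t|^{2+\nu}.
\end{equation}

By \eqref{conv}, $v_2$ is H\"older continuous in $z_2$ with exponent $1/(\sigma-1)$. Since $a=f(z_1,v_2)$, we may take $\nu=\alpha/(\sigma-1)$ and $\epsilon=C\delta\alpha$. Let $z$ maximize $(r_0-|z|)^2v_{22}(z)$ on $\overline B_{r_0}$, and take $r=(r_0-|z|)/2$ and $S=4v_{22}(z)$. Letting $t\to0$ in \eqref{two} gives $v_{22}(z)\le Cr^{-2}+C\delta v_{22}(z)$. So $v_{22}\le C$ in $B_{r_0/2}$ if $\delta$ is small.

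In this ball we may now take $\nu=\alpha$ and $\epsilon,S\le C$. By \eqref{two} and Lemma~\ref{diff}, the $C^\alpha$ seminorm of $v_{22}(0,\cdot)$ on $[-c,c]$ is at most $C/(\alpha(1-\alpha))$. The same then holds for $u_{22}(0,t)=1/v_{22}(0,u_2(0,t))$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma~\ref{beta}, \eqref{K} holds with $\kappa=1-\beta_2$. Fix $x\in B_{3/4}$ and a unit vector $\xi$, and set
\[
r:=(c\alpha/M)^{1/\alpha},\qquad h:=(u-l_x)(x+r\xi)\le\min\{Cr,Kr^2\}.
\]
Since $x+r\xi\in\partial Z_h(x)$, we can normalize $Z_h(x)$ so that $Le_2=r'\xi$ with $r'\sim r$. If $c$ is small, Lemma~\ref{part} applies to $\tilde u$ and yields
\[
|\Delta^3_{t\xi}u(x)|\le\frac C{\alpha(1-\alpha)}Kr^{-\alpha}|t|^{2+\alpha}
\]
for $|t|\le cr$. For larger $t$ this follows from \eqref{K}. As $r^{-\alpha}=M/(c\alpha)$, we conclude by Lemma~\ref{diff}.
\end{proof}

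\section{Proof of Theorem \ref{T3}}\label{S4}

In \cite{FJM}, the right-hand side of a singular solution is regularized first, and the resulting change in the solution is estimated afterwards. Here we let the new right-hand side depend on the unknown, in a way that forces the solution to stay near a prescribed function. Set
\[
\Theta(s):=\max\{-1,\min\{1,s\}\}.
\]

\subsection{Approximation and Proof of (i) and (ii)}

Let $u$ be a solution in $B_4$, and let $\beta$ be admissible. For small $\ell>0$, put $t:=\ell^{1+\beta}$ and solve
\[
\det D^2u_\ell=f_\ell:=\frac{\Lambda+\lambda}2+\frac{\Lambda-\lambda}2\,\Theta\Big(\frac{u_\ell-u}t\Big)\quad\text{in }B_3,\qquad u_\ell=u\quad\text{on }\partial B_3.
\]
Such a $u_\ell$ exists by Schauder's fixed point theorem and the compactness and stability of Alexandrov solutions. We have $f_\ell=\Lambda$ on $\{u_\ell>u+t\}$ and $f_\ell=\lambda$ on $\{u_\ell<u-t\}$. By the comparison principle both sets are empty, so $|u_\ell-u|\le t$.

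For $\ell\le\ell_0$ universal, $u_\ell$ therefore has a universal modulus of strict convexity in $B_2$, and hence a $C^{1,\beta}$ bound in $B_1$. By interpolation, $|\nabla(u_\ell-u)|\le C\ell^\beta$ in $B_1$. Thus $|\nabla f_\ell|\le C/\ell$, and
\begin{equation}\label{fl}
[f_\ell]_{C^\alpha(B_1)}\le C\ell^{-\alpha}.
\end{equation}

To prove (i), let $\nu\in\{0,\alpha\}$, and suppose that $\|D^2u\|_{C^\nu(B_{1/2})}\le CM^s$ for all solutions, where $0\le\alpha s<1+\nu-\beta_n$. Applying this to $u_\ell$, we get in $B_{1/2}$
\[
|\Delta^3_zu|\le8\ell^{1+\beta}+C\ell^{-\alpha s}|z|^{2+\nu}.
\]
Choosing $\ell$ to balance the two terms gives
\[
|\Delta_z^3u|\le C|z|^\gamma,\qquad\gamma:=\frac{(1+\beta)(2+\nu)}{1+\beta+\alpha s}.
\]
For $\beta$ close to $\beta_n$ we have $\gamma>1+\beta_n$. Since $\beta_n<1$, the characterization of H\"older spaces by finite differences shows that some exponent larger than $\beta_n$ is admissible. This is a contradiction.

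To prove (ii), take $u=\bar u$ from Lemma~\ref{beta} and $\beta=\beta_2$. Then $|\Delta^3_{re_2}\bar u(0)|=cr^{1+\beta}$ with $c>0$. For $r=C\ell$, it follows that $|\Delta^3_{re_2}u_\ell(0)|\ge t$. Hence, decreasing $\ell_0$ if necessary,
\[
[D^2u_\ell]_{C^\alpha(B_{1/2})}\ge c\,\ell^{\beta-1-\alpha}.
\]
In view of \eqref{fl}, it remains to take $M_0=C/\ell_0$ and $\ell=\ell_0(M_0/M)^{1/\alpha}$.

\subsection{Notation and Reduction of (iii)}

In the rest of this section, constants depend only on $\alpha$. By adding a quadratic in the other variables, it is enough to treat $n=3$. We write $x=(x',y)\in\mathbb R^2\times\mathbb R$, with polar coordinates $(r,\varphi)$ for $x'$, and
\[
q(x):=|x|^2/2,\qquad x^*:=(x',-y),\qquad\mathcal O:=\{x_1,x_2,y>0\}.
\]
Part (iii) comes from the failure of Lemma~\ref{part} in three dimensions.

\begin{prop}\label{P}
For every large $N$, there is a convex $U\in C^2(\mathbb R^3)$, equal to $q$ outside $B_{9/10}$, such that $F:=\det D^2U$ is Lipschitz,
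\[
C^{-1}\le F\le C,\qquad|\partial_yF|\le C,\qquad|\nabla F|\le CN^{24/\alpha},
\]
and the $C^\alpha$ seminorm of $U_{yy}$ on some vertical segment in $B_{1/4}$ is at least $N^{\alpha/2}$.
\end{prop}

To deduce (iii), we place $U$ inside a very eccentric section, using the anisotropic scaling of \cite{W,FJM}. Fix $\epsilon\in(0,1/4)$ and a small $h>0$, and let $T:=\operatorname{diag}(h^\epsilon,h^{1/2},h^{1-\epsilon})$. Choose a smooth $\Gamma$ with $\Gamma(s)=s^2/2$ for $s\le2$, $\Gamma''>0$, and $\Gamma'\le3$. Then $0\le h\Gamma(|T^{-1}x|)\le3h^\epsilon|x|$. So a regularized maximum of $q$ and $h\Gamma(|T^{-1}x|)+1/8$ is a smooth function $P$ with $D^2P>0$, equal to $q$ outside $B_{3/4}$ and to $hq(T^{-1}x)+1/8$ in $TB_2$. Define
\[
\mathcal SU:=\begin{cases}hU(T^{-1}x)+1/8&\text{in }TB_1,\\P&\text{elsewhere.}\end{cases}
\]
Let $u:=\mathcal S^kU$, where $H:=h^k$ and $N:=H^{-\alpha/96}$. Since $\det T=h^{3/2}$, the density $f:=\det D^2u$ is bounded above and below independently of $k$. As $u=q$ outside $B_1$, its modulus of strict convexity is also independent of $k$. Moreover, $|\nabla f|\le C/H$, because $N^{24/\alpha}=H^{-1/4}$. Thus
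\[
[f]_{C^\alpha(B_1)}\le CH^{-\alpha}\qquad\text{and}\qquad[u_{yy}]_{C^\alpha(B_{1/2})}\ge H^{1-(2+\alpha)(1-\epsilon)-\alpha^2/192}.
\]
Letting $k\to\infty$ gives $\rho_3\ge1+\frac1\alpha+\frac\alpha{192}-\frac{3\epsilon}\alpha$ for all sufficiently large $\Lambda/\lambda$. For small $\epsilon$ this is (iii). It remains to prove Proposition~\ref{P}.

\subsection{Construction of the Model}

Let now $\tau:=e^{-160/\alpha}$. Choose $W$ smooth on $(0,\infty)$, with $W(0+)=0$ and $W''>0$, such that
\[
W'(r)=r\ \text{ for }r\ge1,\qquad W'(\tau r)=\tau W'(r)\ \text{ for }r\le2,\qquad W'(1/2)=4\tau.
\]
Set $V:=W(r)+y^2/2$. Then $V(\tau x)=\tau^2V(x)$ in $B_2$, and $A_0:=\cof D^2V$ is uniformly elliptic and smooth off the axis $\{r=0\}$.

The linearized equation has a solution which is cubic in its symmetries but decays almost quadratically. Indeed, $y\,g(r)\sin2\varphi$ solves $\tr(A_0D^2\,\cdot\,)=0$ provided $\mu:=rg'/g$ satisfies
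\[
r\mu'+\mu^2-\mu=\frac{rW''}{W'}(4-\mu).
\]
The interval $[1,4]$ is invariant as $r$ increases, so there is a solution on $(0,\infty)$ with values in it. Then $\mu-1\le3rW''/W'-r\mu'$. Using this on $[2\tau,1/2]$, where $W'$ only doubles, and $\mu-1\le3$ elsewhere, we get
\[
\int_\tau^1(\mu-1)\frac{dr}r\le3+9\log2<10.
\]
The same holds on each $[\tau^{j+1},\tau^j]$. Normalizing $g(1)=1$, we obtain $cr^{1+\alpha/16}\le g(r)\le r$ for $r\le1$.

Fix a closed ball $\mathcal B\subset\mathcal O\cap B_2\cap\{r>1\}$ and a smooth $s\ge0$, $s\not\equiv0$, supported in $\mathcal B$. Extend $s$ from $\mathcal O$ to be odd in each coordinate. Let $b>0$ solve
\[
\tr(A_0D^2b)=-s\quad\text{in }\mathcal O\cap B_2,\qquad b=0\quad\text{on }\partial(\mathcal O\cap B_2).
\]
The boundary Harnack principle \cite{DS} states that two positive solutions of a uniformly elliptic nondivergence equation, which vanish on a Lipschitz portion of the boundary, are locally comparable up to that portion. Hence $b\ge c\,y\,g(r)\sin2\varphi$ near the origin, and $b\ge c\theta^{2+\alpha/16}$ on $\theta\mathcal B$ for small $\theta$. We can therefore fix a power $\theta<1$ of $\tau$ such that
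\begin{equation}\label{b}
b\ge3\epsilon_0\quad\text{on }\mathcal B\cup\theta\mathcal B,\qquad\epsilon_0:=\theta^{2+\alpha/8}\max b.
\end{equation}
Let $D:=\{b>\epsilon_0\}\Subset\mathcal O\cap B_2$, and let $\Sigma\subset B_2\setminus\{r=0\}$ be a compact neighborhood of $\overline D\cup\overline D{}^*$. The slow decay persists for functions close to $V$.

\begin{lem}\label{slow}
There is $\delta_0>0$ with the following property. Let $w\in C^2(B_2)$ be convex, with
\[
|w-V|\le\delta_0\ \text{ in }B_2\qquad\text{and}\qquad|\det D^2w-\det D^2V|\le\delta_0\ \text{ on }\Sigma.
\]
Assume that in $\mathcal O\cap B_2$, for some $m_0\ge0$,
\[
\psi(x):=w(x)-w(x^*)\ge0\qquad\text{and}\qquad\det D^2w(x^*)-\det D^2w(x)\ge m_0s(x).
\]
Then $\psi\ge m_0b/3$ on $\mathcal B$. Moreover, if $\psi\ge mb$ on $\mathcal B$ with $m\ge0$, then $\theta^{-2}\psi(\theta\,\cdot)\ge\theta^{\alpha/8}mb$ on $\mathcal B$.
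\end{lem}

\begin{proof}
First, $D^2w\to D^2V$ in $L^6(D\cup D^*)$ along any sequence with $\delta_0\to0$. Indeed, Caffarelli's $W^{2,p}$ estimate for almost constant densities \cite{C2}, applied in small sections, bounds $D^2w$ in $L^7(D\cup D^*)$. The matrices $Q:=(D^2V)^{-1/2}D^2w\,(D^2V)^{-1/2}$ converge weakly to $\Id$, and $\det Q\to1$ uniformly. So the nonnegative function $\tr Q-3(\det Q)^{1/3}$ tends to $0$ in $L^1$. Hence $Q\to\Id$ in measure, and therefore in $L^6$.

Let $w^*(x):=w(x^*)$ and $A:=\int_0^1\cof\big(tD^2w+(1-t)D^2w^*\big)\,dt$. In $D$ we have $\tr(AD^2\psi)\le-m_0s$, and $\det A\ge c$ by Minkowski's inequality. Also, $\tr(AD^2b)+s\to0$ in $L^3(D)$. So for small $\delta_0$, the error caused by this term in the ABP estimate \cite[Theorem 9.1]{GT} is at most $\epsilon_0$.

Comparing $\psi$ with $m_0(b-\epsilon_0)$ in $D$ gives $\psi\ge m_0(b-2\epsilon_0)$. Comparing it with $m(b-\epsilon_0)$ in $D\setminus\mathcal B$, where $s=0$, gives $\psi\ge m(b-2\epsilon_0)$. Both claims now follow from \eqref{b}.
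\end{proof}

\subsection{Construction of $U$}

Let $R:=N^{\alpha/10}$, let $r_N$ be the largest power of $\tau$ below $N^{-11/\alpha}$, and let $t:=r_N^2$. Let $w_N(x')$ be the radial function with $w_N(0)=0$ whose radial derivative is $r$ for $r\le r_N$ and $W'(r)$ for $r\ge r_N$. It is smooth, and $|w_N-W|\le Ct$. Put $f_N:=\det D^2w_N$.

Fix a smooth even cutoff $\chi$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Fix also a smooth cutoff $\zeta(r)$, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$. For a convex $u\in C(\overline B_N)$ and $r\le R$, set
\[
\underline u(x'):=\min_{|y|\le N/2}u(x',y),\qquad E:=\underline u-w_N-(\underline u-w_N)(Re_1).
\]
With a small $\delta>0$, to be chosen independently of $N$, define
\[
F_u(x):=1+\chi(y/N)\Big(f_N(x')\big[1+\delta\zeta(r)\,\Theta(E(x')/t)\big]-1\Big)-\frac{s(x)}N.
\]
The penalization does not depend on $y$. For large $N$ we have $C_0^{-1}\le F_u\le C_0$, and $F_u=1$ for $r\ge3$. We claim that the problem
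\begin{equation}\label{fix}
\det D^2u=F_u\quad\text{in }B_N,\qquad u=q\quad\text{on }\partial B_N
\end{equation}
has a solution which is \emph{symmetric}, that is, invariant under changing the signs of any two coordinates.

Consider the closed convex set of symmetric $F\in C(\overline B_N)$ with $C_0^{-1}\le F\le C_0$ and $F=1$ for $r\ge3$. For such $F$, let $u$ solve $\det D^2u=F$ with boundary values $q$. Compare $u$ with $W_\pm(r)+y^2/2$, where
\[
W_\pm'(r)=\big(r^2+(C_0^{\pm1}-1)\min\{r,3\}^2\big)^{1/2},\qquad W_\pm(N)=N^2/2.
\]
This gives
\begin{equation}\label{log}
|u-q|\le C\log N\qquad\text{in }B_N.
\end{equation}
By convexity, $|\nabla\underline u|\le C\log N$ for $r\le3$. Hence
\begin{equation}\label{lip}
|\nabla F_u|\le CN^{23/\alpha}\qquad\text{and}\qquad|\partial_yF_u|\le C/N.
\end{equation}
The map $F\mapsto F_u$ is thus continuous and compact, and it preserves our set. Schauder's theorem gives a solution $u$ of \eqref{fix}. It is strictly convex and $C^{2,\alpha}$ in the interior.

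As $N\to\infty$, the function $N^{-2}u(N\,\cdot)$ converges uniformly to $q$, and its density is $1$ for $|x|>2/3$. By Pogorelov's estimate and higher regularity, the convergence is smooth on $\{3/4\le|x|\le9/10\}$. Let $U$ be obtained by joining this function to $q$ with a cutoff in that annulus. By \eqref{lip}, $U$ has all the properties in Proposition~\ref{P}, except possibly the last one.

\subsection{Conclusion of the Proof}

Suppose that the last property fails along a sequence $N\to\infty$. Then
\begin{equation}\label{hyp}
|u_{yy}(x',y)-u_{yy}(x',\bar y)|\le N^{-\alpha/2}|y-\bar y|^\alpha\qquad\text{in }B_{N/4}.
\end{equation}
Taking a second difference of \eqref{log} with step $N^{\alpha/6}$, we deduce that
\begin{equation}\label{eta}
|u_{yy}-1|\le\eta:=CN^{-\alpha/3}\log N\quad\text{in }B_{N/5},\qquad\text{and}\qquad\eta=o(R^{-3}).
\end{equation}
By \eqref{log}, the minimum defining $\underline u(x')$ is attained at a point with $|y|\le C\sqrt{\log N}$. Hence $\underline u$ is $C^2$, and $\det D^2\underline u$ equals $F_u/u_{yy}$ evaluated at that point. Thus
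\begin{equation}\label{slice}
\det D^2\underline u=f_N\big[1+\delta\zeta\,\Theta(E/t)\big]\big(1+O(\eta)\big)\qquad\text{for }r\le R.
\end{equation}

\emph{Step 1: $E=o(\log N)$ on $\{r=R\}$.} As above, $R^{-2}u(R\,\cdot)\to q$ smoothly on compact sets off the axis. So the uniformly bounded functions $(u-q)(R\,\cdot)/\log N$ solve linear equations there, with coefficients converging smoothly to $\Id$. Every subsequential limit is bounded and harmonic in $\mathbb R^3$ minus a line. The line is removable, so the limit is constant. Hence the oscillation of $u-q$ on $\{r=R,\ |y|\le R\}$ is $o(\log N)$, and the claim follows.

\emph{Step 2: $\underline u$ is close to $W$.} Let $\phi(x')\ge0$ be smooth and radial, with $\phi=0$ for $r\le1$ and $\phi=\log r+1-1/r$ for $r\ge2$. In the latter region, $\Delta\phi=-r^{-3}$ and $|D^2\phi|\le Cr^{-2}$. So for a small constant $c_1$, the functions $w_N\pm c_1\delta\phi$ are convex, and their Hessian determinants $J_\pm$ satisfy
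\[
|J_\pm/f_N-1|\le\delta/2\quad\text{for }r\le2,\qquad\pm(1-J_\pm)\ge c\delta r^{-3}\quad\text{for }r\ge2.
\]
Suppose that $E-t-c_1\delta\phi$ has a positive maximum on $\{r\le R\}$. Since $\phi\ge\frac\alpha{10}\log N$ on $\{r=R\}$, Step 1 shows that the maximum is interior. There $\Theta(E/t)=1$ and $\det D^2\underline u\le J_+$. This contradicts \eqref{slice} for large $N$, because $\eta=o(R^{-3})$. Arguing in the same way from below, we get $|E|\le t+c_1\delta\phi$.

By symmetry, $u$ attains its minimum at the origin. From now on we subtract a constant so that $u(0)=0$. Then
\begin{equation}\label{pin}
|\underline u-W|\le C\delta r^2+Ct\qquad\text{for }r\le2.
\end{equation}

\emph{Step 3: $u$ is close to $V$.} Fix $x'$ with $r\le2$, and set
\[
\Psi(y):=u(x',y)-u(0,y),\qquad l:=\Psi'(0)=u_y(x',0).
\]
Since $u(\cdot,y)$ is even and convex, $\Psi\ge0$. By \eqref{eta}, we have $|l|\le C\sqrt{\log N}$, $0\le\Psi(0)-\underline u(x')\le l^2$, and
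\[
0\le\Psi(y)\le\underline u(x')+l^2+ly+\eta y^2\qquad\text{for }|y|\le N/6.
\]
Taking $y=-l/(2\eta)$ gives $l^2\le8\eta\,\underline u(x')$. Together with \eqref{eta} and \eqref{pin}, this yields
\begin{equation}\label{close}
|u-V|\le C(\delta+\sqrt\eta)|x|^2+Ct\qquad\text{in }B_2.
\end{equation}

\emph{Step 4: a lower bound for the odd part.} Let $\psi(x):=u(x)-u(x^*)$. By symmetry, $\psi=0$ on $\partial(\mathcal O\cap B_N)$. Also, $F_u(x^*)-F_u(x)=2s(x)/N\ge0$ in $\mathcal O$. So $\psi\ge0$ in $\mathcal O\cap B_N$ by comparison.

Fix $\delta$ small compared to $\delta_0$. By \eqref{close}, for large $N$, Lemma~\ref{slow} applies to $d^{-2}u(d\,\cdot)$ for every $d=\theta^j\in[N^{-10/\alpha},1]$, since $r_N/d\le N^{-1/\alpha}$. We may take $m_0=2/N$ when $j=0$, and $m_0=0$ otherwise. Let $d\sim N^{-10/\alpha}$ be the smallest of these scales. By induction on $j$,
\begin{equation}\label{low}
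\psi\ge\frac cN\,d^{2+\alpha/8}\qquad\text{on }d\mathcal B.
\end{equation}

\emph{Step 5: an upper bound for the odd part.} By \eqref{close}, $0\le u\le C(|x|^2+d^2)$ in $B_2$. By convexity, $|\nabla u|\le C(|x|+d)$ in $B_{3/4}$. So for $r\le2d$, the function $\Psi$ of Step 3 satisfies
\[
0\le\Psi(y)\le Cd\,(d+|y|)\qquad\text{for }|y|\le1/2.
\]
Also $[\Psi'']_{C^\alpha}\le2$, by \eqref{hyp}. A second difference with step $\sqrt d$ now shows that $|\Psi''|\le Cd^{\alpha/2}$ for $|y|\le\sqrt d$. In this range,
\[
0\le\Psi(y)\le Cd^2+ly+Cd^{\alpha/2}y^2.
\]
Taking $y=\pm d^{1-\alpha/4}$ gives $|l|\le Cd^{1+\alpha/4}$. Since $u(0,\cdot)$ is even, $\psi(x',y)=\Psi(y)-\Psi(-y)$. Therefore $|\psi|\le Cd^{2+\alpha/4}$ in $B_{2d}$.

Comparing with \eqref{low}, we find $d^{-\alpha/8}\le CN$, that is, $N^{5/4}\le CN$. This is false for large $N$. Proposition~\ref{P} follows, and with it Theorem~\ref{T3}.\qed

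\section{Appendix}

That finite differences control H\"older norms is classical. Here we record the dependence on $\alpha$ that was used above.

\begin{lem}\label{diff}
Let $n\ge1$, $r<r'$, and $w\in C^2(B_{r'})$. Assume that $|D^2w|\le S$, and that $|\Delta^3_zw(x)|\le S|z|^{2+\alpha}$ whenever $x,x+3z\in B_{r'}$. Then $[D^2w]_{C^\alpha(B_r)}\le C(n,r,r')\,S/\alpha$.
\end{lem}

\begin{proof}
It is enough to consider points $x,x+z\in B_r$ with $d:=|z|$ small. For any vector $h$,
\[
\Delta^2_{2h}w-4\Delta_h^2w=3\Delta_h^3w+\Delta_h^3w(\cdot+h).
\]
Summing over dyadic scales, we get $|w_{\xi\xi}-d^{-2}\Delta^2_{d\xi}w|\le CSd^\alpha/\alpha$ for every unit vector $\xi$. The mixed difference $\Delta_z\Delta^2_{d\xi}w(x)$ is a signed sum of at most eight third differences, based within $3d$ of $x$ and with steps of length at most $2d$ \cite[Chapter 5, Lemma 4.11]{BS}. So it is bounded by $CSd^{2+\alpha}$. Hence $|\Delta_zw_{\xi\xi}(x)|\le CSd^\alpha/\alpha$.
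\end{proof}

\end{document}
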